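\documentclass{amsart}
\usepackage{mathtools,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{ask}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Rae}{\mathbb{R}_{an,exp}}

\title{Carnot--Carath\'eodory distances and o-minimality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the distance of a Carnot group need not be definable in
any o-minimal structure: on a group of dimension seven and step three
it defines the integers. We decide definability for every free Carnot
group except the one of rank two and step four, and we deduce that a
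generic sub-Riemannian distance of large corank defines the integers.
\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Agrachev and Sarychev \cite{AS}, the
Carnot--Carath\'eodory distance on a Carnot group of step two is
subanalytic. In higher step this fails. The flat Martinet sphere is
not subanalytic \cite{ABCK}, and Agrachev and Gauthier \cite{AG}
deduced the same for the distance on free Carnot groups of step at
least three, and for generic distances of large corank.

The obstruction in these results is an exponentially small term, which
is harmless once $\exp$ and $\log$ are allowed. The log-exp category
has been used in this way for Martinet spheres \cite{ABCK,BT} and for a
section of the Engel sphere \cite{SP}. This leads to the following
question.

\begin{ask}\label{ask:main}
Is the distance of every Carnot group definable in some o-minimal
expansion of the real field?
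\end{ask}

A positive answer would give finite stratifications of all spheres and
uniform finiteness for their geodesics, in spite of abnormal
minimizers. (See \cite{LLNPR} for a recent application of o-minimality
to abnormal curves.)

\medskip

We answer Question \ref{ask:main} negatively, and in the strongest
form. We find a Carnot group of rank $3$, step $3$ and dimension $7$
whose distance defines $\ZZ$ over the real field (Theorem
\ref{thm:step3}). The same happens in rank $2$ and step $5$ (Theorem
\ref{thm:rank2}). In particular the spheres of these groups are neither
log-exp nor Pfaffian. In both cases the cause is a globally minimizing
ray that winds infinitely often around an abnormal line.

On the positive side, the distance of the Cartan group is definable in
$\Rae$ (Theorem \ref{thm:cartan}). It follows that, for
$(r,s)\neq(2,4)$, the free Carnot group of rank $r\geq2$ and step $s$
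has an o-minimal distance if and only if $s\leq2$ or $(r,s)=(2,3)$
(Theorem \ref{thm:free}). We do not decide the case $(2,4)$.

The negative answer is also the typical one. If $r\geq3$ and the
dimension is at least $r(r+1)(2r+1)/6$, or if $r=2$ and the dimension
is at least $14$, then the distance of a generic germ of a
sub-Riemannian structure of rank $r$ defines $\ZZ$ (Theorem
\ref{thm:generic}).

\subsection{The structure of the paper}

Section \ref{sec:prelim} collects the facts on o-minimal structures and
sub-Riemannian distances that we use.

In Section \ref{sec:ray} we show how to define $\ZZ$ from an
oscillating ray, and in Section \ref{sec:wild} we construct two such
rays.

In Section \ref{sec:cartan} we treat the Cartan group.

In Section \ref{sec:free} we draw the consequences for free Carnot
groups and for generic structures.

\section{Preliminaries}\label{sec:prelim}

\subsection{O-minimal structures}

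Definable always means definable with parameters. A real-valued
function $f$ on a subset of $\RR^m$ is called \emph{wild} if $\ZZ$ is
definable in $(\RR,+,\cdot,f)$. A wild function is not definable in any
o-minimal expansion of the real field.

\begin{fact}[See \cite{DMM}]
The expansion $\Rae$ of the real field by the restricted analytic
functions and the exponential function is o-minimal.
\end{fact}

\begin{fact}[See \cite{CLR,CM}]\label{fact:int}
Let $A\subseteq\RR^m$ and $\varphi\colon A\times\RR\to\RR$ be
semialgebraic, and assume that $\varphi(a,\cdot)$ is integrable for
every $a\in A$. Then $a\mapsto\int_\RR\varphi(a,y)\,dy$ is definable in
$\Rae$.
\end{fact}

\subsection{Carnot groups and homogeneous systems}

We refer to \cite{ABB} for basics on sub-Riemannian geometry.

Let $X_1,\dots,X_r$ be smooth bracket generating vector fields on a
connected open subset of $\RR^n$. A \emph{horizontal curve} is a
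solution of $\dot\gamma=\sum u_iX_i(\gamma)$ with an integrable
\emph{control} $u$. Its length is $\int|u|$, and it has \emph{unit
speed} if $|u|=1$ almost everywhere. The distance between two points is
the infimum of the lengths of the horizontal curves joining them.

A \emph{Carnot group} of rank $r$ and step $s$ is a simply connected
Lie group $G$ with a graded Lie algebra
$\fg=V_1\oplus\dots\oplus V_s$ generated by $V_1$, together with an
inner product on the $r$-dimensional space $V_1$. We identify $G$ with
$\fg$ by the exponential map. Then the group law is polynomial, and so
are the dilations $\delta_\lambda$, which act on $V_j$ by $\lambda^j$.
An orthonormal basis $e_1,\dots,e_r$ of $V_1$, viewed as a family of
left-invariant vector fields, gives the distance $d_G$. Since
$d_G(1,\delta_\lambda g)=\lambda d_G(1,g)$, the distance and its unit
sphere are definable from each other. We write $F(r,s)$ for the free
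Carnot group of rank $r$ and step $s$.

\begin{definition}
A \emph{homogeneous system} of step at most $s$ is a bracket generating
family of polynomial vector fields $X_1,\dots,X_r$ on $\RR^n$, together
with weights $w_1,\dots,w_n\in\{1,\dots,s\}$ for the coordinates, such
that the coefficient of $\partial_j$ in every $X_i$ is weighted
homogeneous of degree $w_j-1$.
\end{definition}

Every Carnot group is a homogeneous system. We allow some $X_i$ to be
zero; adding zero fields does not change the distance. The following
standard reduction is used for subanalyticity in \cite{AG}.

\begin{lemma}\label{lem:quot}
Let $X_1,\dots,X_r$ be a homogeneous system of step at most $s$ on
$\RR^n$, with distance $\rho$. Let $G$ be a Carnot group of rank $r$
such that $e_i\mapsto X_i$ extends to a homomorphism of Lie algebras;
for instance $G=F(r,s)$. Then $G$ has a transitive polynomial right
action on $\RR^n$ with
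\[
\rho(p,q)=\inf\{d_G(1,g)\colon p\cdot g=q\}.
\]
In particular $\rho$ is definable in $(\RR,+,\cdot,d_G)$.
\end{lemma}

\begin{proof}
A bracket of length $k$ of the $X_i$ lowers weighted degrees by $k$, so
it vanishes when $k>s$. Hence $F(r,s)$ satisfies the hypothesis. For
the same reason every field $Y$ in the Lie algebra generated by the
$X_i$ is complete, and its time-one flow is given by the finite sums
$\sum_kY^kx_j/k!$. So the homomorphism integrates to a polynomial right
action, which is transitive by Chow's theorem. If $g(\cdot)$ is the
horizontal curve in $G$ starting at $1$ with control $u$, then
$p\cdot g(\cdot)$ is the horizontal curve starting at $p$ with control
$u$. The formula follows.
\end{proof}

\subsection{Minimizers}

A \emph{minimizer} is a unit speed horizontal curve whose length is the
distance between its endpoints. A \emph{ray} is a curve on
$[a,\infty)$ whose restrictions to compact intervals are minimizers.

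For a covector $\lambda$ put $h_i(\lambda)=\lambda(X_i)$. A horizontal
curve is \emph{normal} if it is the projection of a trajectory of the
Hamiltonian $\frac12\sum h_i^2$. A curve with control $u$ is
\emph{abnormal} if it is the projection of a nowhere zero trajectory
$\lambda$ of the Hamiltonian $\sum u_ih_i$ along which all $h_i$
vanish. In both cases
\begin{equation}\label{eq:h}
\dot h_j=\sum_iu_i\,\lambda([X_i,X_j]),
\end{equation}
with $u_i=h_i$ in the normal case. Restrictions of abnormal curves are
abnormal, and normal curves of a homogeneous system are analytic.

\begin{fact}[See {\cite[Chapters 3 and 4]{ABB}}]\label{fact:pmp}
In a homogeneous system any two points are joined by a minimizer, and
every minimizer is normal or abnormal.
\end{fact}

\section{An oscillating ray defines the integers}\label{sec:ray}

The last step of the next proof is the asymptotic extraction of groups
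from \cite{Mi}.

\begin{lemma}\label{lem:ray}
Let $\rho$ be the distance of a homogeneous system whose fields are
linearly independent at every point. Let
$\gamma\colon[a,\infty)\to\RR^n$ be an analytic ray whose restriction
to $[a,a+1]$ is not abnormal. Assume that the zeros of one of the
coordinates of $\gamma$ form a sequence $\tau_1<\tau_2<\dotsb$ with
$\tau_{k+1}-\tau_k\to\pi$. Then $\rho$ is wild.
\end{lemma}

\begin{proof}
We claim that
\[
\gamma([a+1,\infty))=\{q\colon\rho(\gamma(a),q)=1+\rho(\gamma(a+1),q)\}.
\]
The left side is contained in the right side because $\gamma$ is a ray.
Let $q$ belong to the right side. Follow $\gamma$ on $[a,a+1]$, and
then a minimizer from $\gamma(a+1)$ to $q$. The resulting curve is a
minimizer. It is not abnormal, since its first part is not. By Fact
\ref{fact:pmp} it is analytic, so it coincides with $\gamma$ on its
whole domain. This proves the claim.

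Since $\tau=a+\rho(\gamma(a),\gamma(\tau))$, the set
$D=\{\tau_k\colon\tau_k\geq a+1\}$ is definable in
$(\RR,+,\cdot,\rho)$. Hence so is the set
\[
E=\{c\colon\forall\varepsilon>0\ \forall M\ \exists\tau,\tau'\in D\
(\tau,\tau'>M\ \wedge\ |\tau-\tau'-c|<\varepsilon)\}.
\]
For a fixed integer $m$ we have $\tau_{k+m}-\tau_k\to m\pi$.
Conversely, if $j,k\to\infty$ and $\tau_j-\tau_k$ stays bounded, then
$j-k$ stays bounded. Thus $E=\pi\ZZ$.
\end{proof}

We will find rays by the classical method of calibrations.

\begin{lemma}\label{lem:cal}
Let $S$ be a smooth function on an open set $\Omega$ with
$\sum(X_iS)^2=1$, and let $\gamma\colon[a,b]\to\Omega$ be an integral
curve of $\nabla S=\sum(X_iS)X_i$. Then $\gamma$ has unit speed, and
every horizontal curve in $\Omega$ from $\gamma(a)$ to $\gamma(b)$ has
length at least $b-a$.
\end{lemma}

\begin{proof}
Along a curve in $\Omega$ with control $u$ we have
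$\dot S=\sum u_iX_iS\leq|u|$. Along $\gamma$ we have $\dot S=|u|=1$.
\end{proof}

\section{Some Carnot groups have a wild distance}\label{sec:wild}

Infinite geodesics asymptotic to an abnormal line are known in the
Engel group \cite{ArS} and in jet spaces \cite{BM}, where they are
studied by projecting to a small homogeneous space and calibrating
there. We use the same method, in systems where the approach to the
line is a spiral. Our calibrations exist only near the line, so we must
show that competing curves stay there. The estimates for this are of
the kind used by Liu and Sussmann \cite{LS}.

In both systems below there is a coordinate $t$ with $\dot t=u_0$,
where $u=(u_0,u')$ is the control. For a unit speed curve of length
$L$ we write $\Delta f$ for the total increment of a function $f$, and
we define the \emph{excess} of the curve to be
\[
e=L-\Delta t=\int_0^L(1-u_0).
\]
Since $1-u_0\geq0$ and $|u'|^2=1-u_0^2\leq2(1-u_0)$, we have
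\begin{equation}\label{eq:excess}
\int_0^L|u'|^2\leq2e.
\end{equation}

\subsection{Step three}

On $\RR^5$, with coordinates $(t,x,y,w,z)$ of weights $1,1,1,2,3$, put
\begin{equation}\label{eq:sys1}
X_0=\partial_t+(x^2+y^2)\partial_z,\qquad
X_1=\partial_x-y\partial_w,\qquad
X_2=\partial_y+x\partial_w.
\end{equation}
We have $[X_1,X_2]=2\partial_w$, $[X_1,X_0]=2x\partial_z$ and
$[X_2,X_0]=2y\partial_z$. So this is a homogeneous system, and it
generates the graded Lie algebra
\[
\langle X_0,X_1,X_2\rangle\oplus
\langle\partial_w,\,x\partial_z,\,y\partial_z\rangle\oplus
\langle\partial_z\rangle.
\]
Let $G_7$ be the corresponding Carnot group, with $X_0,X_1,X_2$
orthonormal.

\begin{theorem}\label{thm:step3}
The distance of the system \eqref{eq:sys1} is wild, and so is the
distance of $G_7$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:quot} it is enough to treat the system. Write
$\zeta=x+iy$. On $\Omega=\{|\zeta|<1\}$ consider
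\[
S=t+w-z+\tfrac13(1-|\zeta|^2)^{3/2}.
\]
Then
\[
X_0S=1-|\zeta|^2,\qquad
X_1S+iX_2S=\bigl(i-\sqrt{1-|\zeta|^2}\bigr)\zeta,
\]
and so $\sum(X_jS)^2=(1-|\zeta|^2)^2+(2-|\zeta|^2)|\zeta|^2=1$.
Differentiation shows that the curve $\gamma$ given for $\tau>0$ by
\[
t=\tau-\tanh\tau,\qquad\zeta=\frac{\exp(i\tau)}{\cosh\tau},\qquad
w=\tanh\tau,\qquad z=\tfrac13\tanh^3\tau
\]
is an integral curve of $\nabla S$.

\medskip

We show that $\gamma$ is a ray on $[a,\infty)$ when $a$ is large. Let
$b>a$, and consider any unit speed horizontal curve from $\gamma(a)$ to
$\gamma(b)$ of length $L\leq b-a$. From its endpoints we obtain
\[
e\leq1-\tanh a,\qquad\Delta z\leq\tfrac13(1-\tanh^3a).
\]
Let $R$ be the maximum of $|\zeta|$ on this curve. Since
$\dot z=|\zeta|^2u_0$,
\[
\int|\zeta|^2=\Delta z+\int|\zeta|^2(1-u_0)\leq\Delta z+eR^2.
\]
The derivative of $|\zeta|^2$ is at most $|\zeta|^2+|u'|^2$. With
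\eqref{eq:excess} this gives
\[
R^2\leq\cosh^{-2}a+\Delta z+eR^2+2e.
\]
Hence for large $a$, independently of $b$ and of the curve, we have
$R<1$. The curve then lies in $\Omega$, and $L\geq b-a$ by Lemma
\ref{lem:cal}. So $\gamma$ is a ray on $[a,\infty)$.

\medskip

Suppose that $\lambda$ is an abnormal lift of $\gamma$ on $[a,a+1]$.
Its components $\lambda_t,\lambda_w,\lambda_z$ are constant, because
the fields do not depend on $t,w,z$. As
$h_0=\lambda_t+\lambda_z|\zeta|^2$ vanishes and $|\zeta|$ is not
constant, we get $\lambda_t=\lambda_z=0$. Now \eqref{eq:h} gives
$u_1\lambda_w=u_2\lambda_w=0$, and so $\lambda_w=0$ because
$\dot\zeta\neq0$. Finally $h_1=h_2=0$ gives $\lambda=0$, a
contradiction.

The coordinate $y$ of $\gamma$ vanishes exactly at the multiples of
$\pi$. Thus Lemma \ref{lem:ray} applies.
\end{proof}

\subsection{Rank two}

On $\RR^4$, with coordinates $(t,y,x,z)$ of weights $1,1,2,5$, put
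\begin{equation}\label{eq:sys2}
X_0=\partial_t+y\partial_x+x^2\partial_z,\qquad X_1=\partial_y.
\end{equation}
Since $[X_1,X_0]=\partial_x$ and
$[\partial_x,[\partial_x,X_0]]=2\partial_z$, this is a homogeneous
system of step $5$.

\begin{theorem}\label{thm:rank2}
The distance of the system \eqref{eq:sys2} is wild, and so is the
distance of $F(2,5)$.
\end{theorem}

\begin{proof}
Again it is enough to treat the system. On $T^*\RR^2$, with momenta
$\xi,\eta$ dual to $x,y$, consider the Hamiltonian
\[
H=\tfrac12(1+y\xi-2x^2)^2+\tfrac12\eta^2.
\]
The origin is an equilibrium, and the linearized equations are
\[
\dot x=y,\qquad\dot y=\eta,\qquad\dot\eta=-\xi,\qquad\dot\xi=4x.
\]
The eigenvalues are $\pm1\pm i$, and the stable plane is
\[
\xi=-4x-2y,\qquad\eta=-2x-2y.
\]
So the local stable manifold is a smooth graph over a disc $U$ centred
at the origin of the $(x,y)$-plane. It lies in $\{H=\frac12\}$. It is
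Lagrangian, because the flow preserves the symplectic form and
contracts its tangent vectors. Hence it is the graph of $d\Phi$ for a
smooth function $\Phi$ on $U$.

On $\Omega=\{(x,y)\in U\}$ put $S=t-2z+\Phi(x,y)$. Then
\[
X_0S=1+y\Phi_x-2x^2,\qquad X_1S=\Phi_y,\qquad(X_0S)^2+(X_1S)^2=1.
\]
The $(x,y)$-component of $\nabla S$ is the Hamiltonian vector field of
$H$ on the stable manifold. In the complex coordinate $v=(x+y)+ix$ it
reads
\[
\dot v=(-1+i)v+O(|v|^2).
\]
Let $\gamma$ be an integral curve of $\nabla S$ for which $v(0)$ is
small and nonzero. It is defined on $[0,\infty)$, and it is analytic
because $H$ is a polynomial. Along $\gamma$ the function $v$ never
vanishes, it tends to $0$ exponentially, and the derivative of $\arg v$
tends to $1$. Thus for large $a$ the zeros of $x=\operatorname{Im}v$ in
$[a,\infty)$ form a sequence whose gaps tend to $\pi$. Also
$1-u_0=O(|v|^2)$ along $\gamma$.

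\medskip

Let $b>a$, and consider any unit speed horizontal curve from
$\gamma(a)$ to $\gamma(b)$ of length $L\leq b-a$. Its excess is at most
that of $\gamma$ on $[a,b]$. Let $r_0^2$ be the initial value of
$x^2+y^2$ on this curve, and let $R^2$ be the maximal value. By the
exponential decay, the quantities $e$, $r_0$, $\Delta z$ and
$\Delta(xy)$ tend to $0$ as $a\to\infty$, uniformly in $b$ and in the
curve. From $\dot z=x^2u_0$ we get
\[
\int x^2\leq\Delta z+eR^2.
\]
The derivative of $xy$ is $y^2u_0+xu_1$, so by \eqref{eq:excess}
\[
\int y^2=\Delta(xy)-\int xu_1+\int y^2(1-u_0)
\leq|\Delta(xy)|+\tfrac12\int x^2+e+eR^2.
\]
The derivative of $x^2+y^2$ is $2xyu_0+2yu_1\leq x^2+2y^2+u_1^2$.
Combining these bounds,
\[
R^2\leq r_0^2+2\Delta z+2|\Delta(xy)|+4e+4eR^2.
\]
Hence for large $a$ the curve lies in $\Omega$, and $L\geq b-a$ by
Lemma \ref{lem:cal}. So $\gamma$ is a ray on $[a,\infty)$. We may also
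assume that $u_0>0$ along this ray.

\medskip

Suppose that $\lambda$ is an abnormal lift of $\gamma$ on $[a,a+1]$.
Then $\lambda_y=h_1=0$, and \eqref{eq:h} gives $u_0\lambda_x=0$, so
$\lambda_x=0$. The component $\lambda_z$ is constant and
$\dot\lambda_x=-2u_0x\lambda_z$, so $\lambda_z=0$. Finally
$\lambda_t=h_0=0$, a contradiction. Thus Lemma \ref{lem:ray} applies.
\end{proof}

\section{The distance of the Cartan group is definable in $\Rae$}
\label{sec:cartan}

The Cartan group is $F=F(2,3)$. It is well known that its geodesics
project to Euler's elasticae, and their cut times were determined by
Ardentov and Hakavuori \cite{AH}, completing work of Sachkov. We need
only a crude bound, for which we include a proof.

Consider the homogeneous system
\[
X_1=\partial_x+y\partial_{z_1}+y^2\partial_{z_2}+xy\partial_{z_3},
\qquad X_2=\partial_y
\]
on $\RR^5$. As $\dim F=5$, the polynomial map $g\mapsto0\cdot g$ of
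Lemma \ref{lem:quot} is a covering of $\RR^5$, hence a bijection. We
use it as a chart. A horizontal curve starting at $1$ is then the lift
of a plane curve $\sigma=(x,y)$ starting at $0$, and its endpoint is
\begin{equation}\label{eq:end}
\Bigl(\Delta x,\ \Delta y,\ \int_\sigma y\,dx,\ \int_\sigma y^2\,dx,\
\int_\sigma xy\,dx\Bigr).
\end{equation}
Rotations of the plane extend to isometric automorphisms of $F$, and
this action is semialgebraic.

Call a unit speed plane curve an \emph{elementary arc} if $\dot y\neq0$
in the interior of its domain and $\dot x=f(y)$ for a polynomial $f$ of
degree at most $2$.

\begin{lemma}\label{lem:arcs}
After a rotation, the projection of a minimizer in $F$ is a
concatenation of at most seven elementary arcs.
\end{lemma}

\begin{proof}
Let $\sigma\colon[0,L]\to\RR^2$ be the projection. We may assume that
the minimizer starts at $1$. For a normal or abnormal lift $\lambda$
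the components $\lambda_{z_j}$ are constant, so
\[
h_3=\lambda([X_2,X_1])=\lambda_{z_1}+2y\lambda_{z_2}+x\lambda_{z_3}
\]
is an affine function of $(x,y)$. In the abnormal case this affine
function is nonzero, and by \eqref{eq:h} it vanishes on $\sigma$. Then
$\sigma$ lies in a line, and by minimality it is a segment. In the
normal case write $\dot\sigma=(\cos\theta,\sin\theta)$; then
\eqref{eq:h} gives $\dot\theta=-h_3$. In particular all minimizers in
$F$ are analytic.

A segment becomes an elementary arc when it is rotated to be vertical.
Otherwise, rotate $\sigma$ so that $\dot\theta$ is an affine function
of $y$ alone. Integrating $\ddot x=-\dot\theta\dot y$, we find a
polynomial $f$ of degree at most $2$ with
\[
\dot x=f(y),\qquad\dot\theta=-f'(y),\qquad\ddot y=-f(y)f'(y).
\]
The function $y$ is not constant. It suffices to show that $\dot y$ has
at most six zeros in $[0,L]$.

Suppose that there are seven. Let $\tau_0$ and $\tau_0+P/2$ be the
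first two. By the last equation $y$ is symmetric about each zero of
$\dot y$. So $y$ has period $P$, consecutive zeros of $\dot y$ differ
by $P/2$, and $\tau_0+3P\leq L$. Fix $0<\varepsilon<P/2$ and consider
the disjoint intervals
\[
I=\tau_0+\varepsilon+[0,P],\qquad J=\tau_0-\varepsilon+[2P,3P].
\]
The function $y$ has the same value at their four endpoints. Each is a
full period, so $\int_Iy^k\,dx=\int_Jy^k\,dx$ for $k=0,1,2$.

Exchange the controls on $I$ and $J$. The new curve agrees with
$\sigma$ outside $I\cup J$. For some $c$, it runs on $I$ through
$\sigma|_J$ translated by $(-c,0)$, and on $J$ through $\sigma|_I$
translated by $(c,0)$. The first four entries of \eqref{eq:end} do not
change, and the last one changes by $c\int_Iy\,dx-c\int_Jy\,dx=0$. So
the new curve also lifts to a minimizer. But it has a corner at
$\tau_0+\varepsilon$, since
\[
\dot y(\tau_0-\varepsilon+2P)=-\dot y(\tau_0+\varepsilon)\neq0.
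\]
This contradicts analyticity.
\end{proof}

\begin{theorem}\label{thm:cartan}
The distance of $F(2,3)$ is definable in $\Rae$.
\end{theorem}

\begin{proof}
An elementary arc starting at $0$ is determined by $f$ and by the final
value $y_1\neq0$ of $y$. The conditions on these data are that $|f|<1$
strictly between $0$ and $y_1$, and that $1-f^2$ has no multiple zero
at $0$ or $y_1$. They are semialgebraic. The element of length is
$|dy|/\sqrt{1-f^2}$, and $dx=f\,|dy|/\sqrt{1-f^2}$. By Fact
\ref{fact:int}, the length and the first four entries of
\eqref{eq:end} are definable functions of $(f,y_1)$.

For the last entry write $\dot\theta=-f'(y)=\alpha+\beta y$. If
$\beta=0$, the arc is part of a circle or of a line. Then $x$ is a
semialgebraic function of $y$ and the data, and Fact \ref{fact:int}
applies again. If $\beta\neq0$, we use
$(\alpha+\beta y)\,dx=d(\sin\theta)$ and $\sin\theta\,dx=f(y)\,dy$.
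Integration by parts gives
\[
\beta\int xy\,dx=\Delta\bigl(x\sin\theta-\tfrac12\alpha x^2\bigr)
-\int_0^{y_1}f(y)\,dy,
\]
which is definable.

Therefore the set $\mathcal A$ of pairs $(g,\ell)$, where $g$ is the
endpoint of the lift of a rotated elementary arc of length $\ell$
starting at $0$, is definable in $\Rae$. Translates of elementary arcs
are elementary. So by Lemma \ref{lem:arcs}, for $g\neq1$,
\[
d_F(1,g)=\min\{\ell_1+\dots+\ell_m\colon m\leq7,\
(g_j,\ell_j)\in\mathcal A,\ g=g_1\dotsm g_m\}.
\]
The theorem follows by left invariance.
\end{proof}

\section{Free Carnot groups and generic structures}\label{sec:free}

The following is a special case of the main result of \cite{AS}; see
also \cite{AG}.

\begin{fact}\label{fact:step2}
The balls of a Carnot group of step at most $2$ are subanalytic.
\end{fact}

Bounded subanalytic sets are definable in $\Rae$. Using dilations, the
distance of such a group is therefore definable in $\Rae$. We can now
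prove the classification announced in the introduction.

\begin{theorem}\label{thm:free}
Let $r\geq2$, $s\geq1$ and $(r,s)\neq(2,4)$. The following are
equivalent.
\begin{enumerate}
\item The distance of every Carnot group of rank at most $r$ and step
at most $s$ is definable in $\Rae$.
\item The distance of $F(r,s)$ is definable in some o-minimal expansion
of the real field.
\item The distance of $F(r,s)$ is not wild.
\item Either $s\leq2$, or $(r,s)=(2,3)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are clear.

If (4) fails, then either $r\geq3$ and $s\geq3$, or $r=2$ and $s\geq5$.
By Lemma \ref{lem:quot} the distance of $F(r,s)$ defines that of the
system \eqref{eq:sys1}, with $r-3$ zero fields added, or that of the
system \eqref{eq:sys2}. By Theorems \ref{thm:step3} and
\ref{thm:rank2}, (3) fails.

If (4) holds, then the distance of $F(r,s)$ is definable in $\Rae$ by
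Fact \ref{fact:step2} or Theorem \ref{thm:cartan}. Lemma \ref{lem:quot}
then gives (1).
\end{proof}

\begin{corollary}
Assume $r,s\geq3$, or $r=2$ and $s\geq5$. Then the distance $D$ of
every left-invariant Riemannian metric on $F(r,s)$ is wild.
\end{corollary}

\begin{proof}
By Pansu's theorem \cite{Pa}, $\lambda^{-1}D(1,\delta_\lambda g)$
converges as $\lambda\to\infty$ to the Carnot--Carath\'eodory distance
from $1$ to $g$ for some inner product on $V_1$. This limit is
definable from $D$. Any two inner products on $V_1$ are related by an
automorphism of $F(r,s)$, so the limit is wild by Theorem
\ref{thm:free}.
\end{proof}

As in \cite{AG}, we pass to general structures through the nilpotent
approximation. Let $X_1,\dots,X_r$ be smooth bracket generating vector
fields near a point $p\in\RR^n$, with distance $d$. Let $n_s$ be the
dimension of the space spanned at $p$ by their brackets of length at
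most $s$. Always $n_s\leq\dim F(r,s)$, and we say that the fields are
\emph{free up to step $s$} at $p$ if equality holds.

\begin{fact}[See {\cite[Sections 4, 5 and 7]{Be}}]\label{fact:cone}
There are polynomial coordinates centred at $p$ and a homogeneous
system $\hat X_1,\dots,\hat X_r$ in these coordinates, with distance
$\hat d$, such that exactly $n_s$ coordinates have weight at most $s$
for each $s$, and
\[
\hat d(0,q)=\lim_{\varepsilon\to0^+}\varepsilon^{-1}
d\bigl(p,(\varepsilon^{w_1}q_1,\dots,\varepsilon^{w_n}q_n)\bigr)
\qquad\text{for all }q\in\RR^n.
\]
\end{fact}

\begin{theorem}\label{thm:generic}
Assume that $r\geq3$ and the fields are free up to step $3$ at $p$, or
that $r=2$ and they are free up to step $5$ at $p$. Then the
restriction of $d(p,\cdot)$ to any neighbourhood of $p$ is wild.

The assumption holds for a Zariski open and dense set of jets at $p$
when $r\geq3$ and $n\geq r(r+1)(2r+1)/6$, and when $r=2$ and $n\geq14$.
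\end{theorem}

\begin{proof}
Let $s=3$ or $s=5$ respectively, and let $F=F(r,s)$. By Fact
\ref{fact:cone} the restriction of $d(p,\cdot)$ defines
$\hat d(0,\cdot)$.

Let $\Pi\colon\RR^n\to\RR^{n_s}$ be the projection to the coordinates
of weight at most $s$. By homogeneity the fields $\hat X_i$ project to
a homogeneous system of step at most $s$. Let $\rho$ be its distance.
Horizontal curves project and lift with the same control, so
\[
\rho(0,q')=\inf\{\hat d(0,q)\colon\Pi(q)=q'\}.
\]
Since $n_s=\dim F$, the polynomial map $g\mapsto0\cdot g$ of Lemma
\ref{lem:quot} is a covering of $\RR^{n_s}$, hence a bijection. Thus
$d_F(1,g)=\rho(0,0\cdot g)$. So $d_F$ is definable from the restriction
of $d(p,\cdot)$, and $d_F$ is wild by Theorem \ref{thm:free}.

Freeness up to step $s$ is a maximal rank condition on the
$(s-1)$-jets of the fields. When $n\geq\dim F$ it is satisfied by the
jets of the generators of $F$ on $F\times\RR^{n-\dim F}$. Finally
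$\dim F(r,3)=r(r+1)(2r+1)/6$ and $\dim F(2,5)=14$.
\end{proof}

\begin{remark}
Our constructions need either two horizontal directions transverse to
the abnormal line, or a coordinate of weight $5$. Neither is available
in $F(2,4)$, and we do not know whether its distance is definable in an
o-minimal structure.
\end{remark}

\end{document}
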